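\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dN}{\mathbb{N}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\mathrm{SL}}

\title{Cutoff with Gaussian profile for congruence lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that random walks on every sequence of congruence $n$-lifts of an arithmetic graph, complex or manifold have a cutoff at the entropic time $h^{-1}\log n$, with a Gaussian profile in a window of order $\sqrt{\log n}$. No $n$-lift mixes faster. The underlying simple group may have any type and any rank, and the step is a density on this group, symmetric or not. The result holds from most starting points, and from all of them for normal lifts of a compact base. We use neither the Ramanujan property nor a density hypothesis: the spectral input is only a gap, at two places. The proof also gives Sarnak's optimal lifting, with no loss in the exponent for principal congruence subgroups. For instance, all but a proportion $\varepsilon$ of $\SL_d(\dZ/q\dZ)$ lifts to matrices of $\SL_d(\dZ)$ of norm at most $C_{d,\varepsilon}\,q^{1+1/d}$.
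\end{abstract}

\section{Introduction}

\subsection{The cutoff phenomenon}
A sequence of Markov chains has a \textbf{cutoff} if its total variation distance to equilibrium falls from near $1$ to near $0$ during a time that is negligible compared with the mixing time. On sparse random graphs, the fall happens at the \textbf{entropic time}, when the entropy of the walk on the universal cover reaches the logarithm of the number of vertices \cite{LS,BLPS}. For random $n$-lifts of a fixed weighted graph, this is due to Conchon-Kerjan \cite{CK} and to Bordenave and Lacoin \cite{BL}. Conchon-Kerjan also proved a Gaussian lower bound on the profile, valid for all lifts, and conjectured that random lifts attain it.

Deterministic lifts are far less well understood. Peres conjectured that all transitive expanders of bounded degree have a cutoff, and the main known cases rest on optimal spectral bounds. Lubetzky and Peres \cite{LP} proved cutoff with a Gaussian profile on Ramanujan graphs; see also \cite{Oz,NS}, and \cite{Al} for a recent extension. Ramanujan complexes were treated in \cite{LLP,CP}. The classical examples of such graphs and complexes are congruence lifts of an arithmetic base. For general congruence lifts, however, the Ramanujan property is either open or false \cite{BLS}.

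The substitute proposed by Sarnak is the density hypothesis, which limits the number of exceptional eigenvalues \cite{SX,GK}. It gives cutoff on principal congruence covers of the modular surface \cite{GKsurf}. It also gives \textbf{optimal lifting}: most pairs of sheets of the lift are joined by a path that is nearly as short as counting allows. Sarnak \cite{Sa} proved optimal lifting for $\SL_2(\dZ/q\dZ)$. The case of $\SL_d(\dZ/q\dZ)$ was settled in \cite{AB,JK,ABN}, and some other subgroups of $\SL_d(\dZ)$ are treated in \cite{KL,As}. These results lose a factor $q^{\varepsilon}$, which is too much to see a profile. Golubev and Kamber \cite[Section 2.3]{GK} conjectured optimal lifting for all congruence subgroups of arithmetic lattices in simple Lie groups.

We determine the cutoff profile of all congruence lifts, without counting any eigenvalues.

\subsection{Random walks on simple groups}
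Let $\dF$ be a local field of characteristic zero and $\bG$ a simply connected, absolutely almost simple $\dF$-group, such that $G:=\bG(\dF)$ is not compact. It acts on its symmetric space or on its Bruhat--Tits building. Fix a base point $o$ (a special vertex in the second case), with stabilizer $K$, and put
$$|g|:=\dist(o,go),\qquad B_R:=\{g\in G:\ |g|\leq R\}.$$
The \textbf{length} $\ell(g)$ is the sum of the positive roots, with multiplicities, evaluated at the Cartan projection of $g$. It is normalized so that $B_1gB_1$ has Haar measure of order $e^{\ell(g)}$.

A probability measure $\mu$ on $G$ is \textbf{admissible} if
\begin{itemize}
\item it has a density, which is $O(e^{-\kappa|g|})$ for every $\kappa$,
\item on every compact set, some convolution power of $\mu$ has a density bounded away from $0$.
\end{itemize}
If $w_t$ has law $\mu^{*t}$, there are $h>0$ and $\sigma\geq0$ such that
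\begin{equation}\label{eq:clt}
\frac{\ell(w_t)-ht}{\sqrt t}\longrightarrow\mathcal N(0,\sigma^2)\quad\text{in law},
\end{equation}
see \cite[Chapters 10 and 13]{BQ}. The constant $h$ is the \textbf{entropy} of the walk on $G$. Moreover $\sigma>0$. Indeed, $\sigma^2$ is the variance of a continuous cocycle of mean $h$ over the flag variety. If it vanished, this cocycle would equal $kh$ at the identity for some $k\geq1$, because the identity lies in the support of some $\mu^{*k}$.

\subsection{Congruence lifts}\label{sec:lifts}
Fix a lattice $\Gamma<G$ and call $M_1:=\Gamma\backslash G$ the \textbf{base}. An \textbf{$n$-lift} is a space $M_n:=\Gamma_n\backslash G$, where $\Gamma_n$ has index $n$ in $\Gamma$. We denote by $m$ its invariant probability measure. Each $\bar x\in M_1$ has a \textbf{fibre} of $n$ points in $M_n$. The random walk started at $x\in M_n$ is at $xw_t$ at time $t$, and we set
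$$d_x(t):=\Vert \dP(xw_t\in\cdot\,)-m\Vert_{TV}.$$
Throughout, $n$ tends to infinity along an arbitrary sequence of integers.

Suppose now that $\bG$ is defined over a number field $F$, that $\dF=F_v$ for some place $v$, and that $\bG(F_u)$ is compact for all archimedean $u\neq v$. Let $\mathbb A$ be the adeles of $F$, and $\mathbb A^v$ the adeles away from $v$. Every compact open subgroup $W<\bG(\mathbb A^v)$ gives a lattice $\Gamma_W:=\bG(F)\cap W$ in $G$. We call $M_n$ a \textbf{congruence lift} if $\Gamma$ and $\Gamma_n$ are of this form. It is \textbf{principal} if $\Gamma_n$ is the kernel of reduction modulo an ideal, in a fixed matrix realization of $\bG$.

A \textbf{correspondence of degree at most $r$} on $M_n$ is a quotient $M'$ of $G$ by a lattice, together with two $G$-equivariant maps $\pi_1,\pi_2:M'\to M_n$ that are at most $r$-to-one. Hecke operators provide such objects.

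\subsection{Results}
We work under two assumptions, whose constants $R,\theta,C$ must not depend on $n$.
\begin{enumerate}[label=\textbf{A.\arabic*}]
\item\label{A1} \textbf{[Spectral gap]} For some $R$ and some $\theta<1$, averaging over $B_R$ has norm at most $\theta$ on the functions of mean zero in $L^2(M_n)$.
\item\label{A2} \textbf{[Hecke symmetry]} There are $r_n\geq2$ with $\log r_n=o(\sqrt{\log n})$, and a random correspondence of degree at most $r_n$ on $M_n$, taking finitely many values, such that
$$\Var_m(\psi)\leq C\,\dE\,|\psi(\pi_1x')-\psi(\pi_2x')|^2\qquad\text{for all }\psi\in L^2(M_n).$$
Here $x'$ is uniform on $M'$.
\end{enumerate}
In Section \ref{sec:check}, we deduce from property $(\tau)$ that \emph{all congruence lifts satisfy these assumptions with $\log r_n=O(\log\log n)$, and principal ones with $r_n=O(1)$}.

For $s\in\dR$, put
$$t_n(s):=\Big\lfloor \frac{\log n}{h}+s\,\frac{\sigma}{h^{3/2}}\sqrt{\log n}\Big\rfloor,\qquad \Phi(s):=\frac1{\sqrt{2\pi}}\int_s^\infty e^{-u^2/2}\,du .$$

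\begin{theorem}\label{thm:main}
Let $(M_n)$ be any sequence of congruence lifts, or more generally of lifts satisfying \ref{A1} and \ref{A2}. Let $\mu$ be admissible. For all $s\in\dR$ and $\bar x\in M_1$,
$$\frac1n\sum_{x\text{ in the fibre of }\bar x}\big|d_x(t_n(s))-\Phi(s)\big|\longrightarrow0 .$$
If every $\Gamma_n$ is normal in $\Gamma$, then $d_x(t_n(s))\to\Phi(s)$ uniformly over the points $x$ above any compact subset of $M_1$.
\end{theorem}

\noindent
In particular, normal congruence lifts of a compact base have a worst-case cutoff. No lift does better, as the following analogue of \cite[Proposition 2]{CK} shows.

\begin{proposition}\label{prop:lower}
For any sequence of $n$-lifts, any admissible $\mu$ and any $s\in\dR$,
$$\liminf_{n\to\infty}\ \inf_{x\in M_n}d_x(t_n(s))\geq\Phi(s).$$
\end{proposition}

\noindent
The Gaussian window comes only from the fluctuations of $\ell(w_t)$. When the length is prescribed, the transition is much sharper.

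\begin{theorem}[\textbf{Sharp optimal lifting}]\label{thm:lifting}
Assume \ref{A1} and \ref{A2}. Let $g_n\in G$ satisfy $\ell(g_n)\geq\log n$, and let $R_n/\log r_n\to\infty$. For all but $o(n^2)$ pairs $(x,y)\in(\Gamma_n\backslash\Gamma)^2$, there is $\gamma\in\Gamma\cap B_{R_n}g_nB_{R_n}$ such that $x\gamma=y$.
\end{theorem}

\noindent
This gives the optimal lifting property of \cite{GK}, in every direction of the Weyl chamber, for all congruence lifts. For principal ones, $R_n$ may tend to infinity arbitrarily slowly. The threshold $\log n$ is then optimal up to an additive constant, since $\Gamma\cap B_RgB_R$ has $O_R(e^{\ell(g)})$ elements.

\subsection{Examples}
\textbf{Finite weighted graphs}\\
Let $\dF$ be $p$-adic and $\Gamma$ torsion-free, and let $\mu$ be bi-invariant under a compact open subgroup $K'$. Then $M_1/K'$ is a finite weighted graph, $M_n/K'$ is an $n$-lift of it in the usual sense, and $d_x(t)$ is the distance to equilibrium on this finite graph. If $K'$ is an Iwahori subgroup, one choice of $\mu$ gives the simple random walk on the chambers of a quotient of the building. The principal congruence quotients thus form quasi-transitive expanders with worst-case cutoff and Gaussian profile, whether they are Ramanujan or not.

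\medskip\noindent
\textbf{Hyperbolic manifolds}\\
Take $G=\mathrm{Spin}(d,1)$, and let $\mu$ be the heat kernel of the Laplacian at time $1$. Then $h=(d-1)^2$ and $\sigma^2=2(d-1)^2$. On congruence hyperbolic $d$-manifolds, Brownian motion is therefore at distance $\Phi(s)+o(1)$ from equilibrium at time $(\log n+s\sqrt{2\log n})/(d-1)^2$. On principal ones, two random points are at distance $(\log n)/(d-1)+O_{\dP}(1)$.

\medskip\noindent
\textbf{Integer matrices}\\
The matrix $\mathrm{diag}(T,\dots,T,T^{1-d})$ has length $d(d-1)\log T$, and $|\SL_d(\dZ/q\dZ)|\leq q^{d^2-1}$. By Theorem \ref{thm:lifting}, for every $q$, all but a proportion $\varepsilon$ of $\SL_d(\dZ/q\dZ)$ lifts to matrices of $\SL_d(\dZ)$ of norm at most $C_{d,\varepsilon}\,q^{1+1/d}$. The same statement holds for $\mathrm{Sp}_{2d}$, with the bound $C_{d,\varepsilon}\,q^{(2d+1)/(d+1)}$.

\subsection{Tools and reasoning}\label{sec:tools}
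The Weyl chamber is coarsely parametrized by elements $a^\lambda$, where $\lambda$ is a vector of nonnegative integers. Let $\nu_\lambda$ be a smoothed uniform measure on the sphere $Ka^\lambda K$. If $w\sim\nu_\lambda$, let $f_{\nu_\lambda}(x,\cdot)$ be the density of $xw$ with respect to $m$. Precise definitions are in Section \ref{sec:basic}. If the sphere embedded in $M_n$, this density would be of order $ne^{-\ell(a^\lambda)}$. Call a sequence $(\lambda_n)$ \textbf{subcritical} if
$$\frac{\log n-\ell(a^{\lambda_n})}{\log r_n}\longrightarrow+\infty .$$

\begin{theorem}[\textbf{Spheres hardly overlap themselves}]\label{thm:spheres}
Assume \ref{A1} and \ref{A2}, and let $\lambda=\lambda_n$ be subcritical. If $x\sim m$ and $w\sim\nu_\lambda$ are independent, then
$$\log f_{\nu_\lambda}(x,xw)\leq\log n-\ell(a^\lambda)+O_{\dP}(\log r_n).$$
\end{theorem}

\noindent
We study the law of a path given its two endpoints. A correspondence turns a path of $M_n$ into a second one with the same steps, whose endpoint carries only $O(\log r_n)$ additional information. This budget is shared among all the steps, so most steps have almost the same conditional law for both paths. By \ref{A2}, this law is then almost independent of the starting point. We use this observation twice.

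In the first use, the conditional law of the first step converges to a deterministic object. Its stabilizer is a parabolic subgroup, which is proper by \ref{A1}. Hence one face of the initial direction of the path can be read from the endpoints, and the entropy lost at each scale is small. In the second use, we show that the sum of these small losses is $O(\log r_n)$. Theorem \ref{thm:main} then follows the three steps of \cite{CK}:
\begin{enumerate}[label=\alph*)]
\item the walk is almost mixed once its length exceeds $\log n$,
\item the spectral gap completes the mixing in $o(\sqrt{\log n})$ further steps,
\item the result passes from a uniform starting point to a given fibre.
\end{enumerate}
Several ideas come from elsewhere. The use of a commuting action to constrain conditional measures along unipotent orbits is at the heart of the measure rigidity theorems of Einsiedler and Katok \cite{EK} and of Lindenstrauss \cite{Li}. Choosing a scale at which a bounded amount of information has no effect is an entropy decrement argument, as in \cite{Tao}. The space $\cH$ of Section \ref{sec:boundary} is modelled on the Radon--Nikodym compactum of \cite{KV}. Ozawa \cite{Oz} derived cutoff on Ramanujan graphs from entropy increments.

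\subsection{Plan}
Section \ref{sec:basic} collects notation and elementary lemmas. Section \ref{sec:boundary} shows that the endpoints of a path determine one face of its direction. The results above are proved in Section \ref{sec:proofs}, and the assumptions are checked for congruence lifts in Section \ref{sec:check}. Section \ref{sec:app} describes the limits of the method.

\section{Basic properties}\label{sec:basic}
\subsection{Notation}
We write $M$ for $M_n$. Constants $C$ do not depend on $n$ or $\lambda$, and $u_n\ll v_n$ means $u_n/v_n\to0$. The inequality $X_n\leq O_{\dP}(u_n)$ means that $X_n^+/u_n$ is tight. Mutual information is denoted by $\MI$. We identify an absolutely continuous measure on $G$ with its density.

Take a maximal split torus whose apartment contains $o$, with simple roots $(\alpha_i)_{i\in\Delta}$. Let $P$ be the corresponding minimal parabolic subgroup and $N^-$ the opposite unipotent subgroup. Choose $a_i$ in the torus with $\alpha_j(a_i)=1$ for $j\neq i$ and $|\alpha_i(a_i)|>1$. If $\dF$ is archimedean, take $\alpha_i(a_i)$ real and positive. Put
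$$Q_i:=\{g:\ (a_i^{-t}ga_i^t)_{t\geq0}\text{ is bounded}\},\qquad U_i:=\{g:\ a_i^tga_i^{-t}\to e\text{ as }t\to+\infty\},$$
and let $K_i$ be the centralizer of $a_i$ in $K$. The subgroups of $G$ containing $P$ are the $Q_\Sigma:=\bigcap_{i\in\Sigma}Q_i$ for $\Sigma\subset\Delta$, with $Q_\emptyset=G$. We fix a metric on each compact space $G/Q_\Sigma$.

For $\lambda\in\dN^\Delta$, let $a^\lambda:=\prod_ia_i^{\lambda_i}$, so that $\ell(a^\lambda)=\sum_i\lambda_i\ell(a_i)$. We order $\dN^\Delta$ coordinatewise and denote its basis by $(\mathbf e_i)$. A sequence $(\lambda_n)$ has \textbf{type} $\Sigma$ if its coordinates in $\Sigma$ tend to infinity and the others are constant. Every sequence has a subsequence of some type. The first four facts below are standard, see \cite{Ma,Mac,BQ}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} We have $G=KP$ and $Q_i=K_iP$. Bi-$K$-invariant measures commute under convolution.
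\item\label{F2} There is $R_0$ such that $G=\bigcup_\lambda B_{R_0}a^\lambda B_{R_0}$.
\item\label{F3} We have $|\ell(bgb')-\ell(g)|\leq C(|b|+|b'|)$. The Haar measure of $B_Ra^\lambda B_R$ is at most $Ce^{CR+\ell(a^\lambda)}$, and that of $\{\ell\leq t\}$ is at most $C(1+t)^Ce^t$.
\item\label{F4} The elements $a^{-\lambda}pa^\lambda$ and $a^\lambda ua^{-\lambda}$ are bounded uniformly in $\lambda$, for $p$ and $u$ in compact subsets of $P$ and $N^-$. If $(\lambda_n)$ has type $\Sigma$ and $q\in Q_\Sigma$, then $a^{-\lambda_n}qa^{\lambda_n}$ is bounded.
\item\label{F5} After replacing $a_i$ by a power, there is a symmetric compact neighbourhood $D_0$ of $e$ in $U_i$, normalized by $K_i$, such that the sets $D_t:=a_i^tD_0a_i^{-t}$ satisfy
$$D_{t+1}D_{t+1}\subset D_t,\qquad \sum_{t\geq1}\dP(\epsilon D_t\not\subset D_0)\leq\tfrac14\quad\text{for $\epsilon$ uniform in }D_0 .$$
Their Haar measures are $|D_t|=e^{-t\ell(a_i)}|D_0|$.
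\end{enumerate}
For \ref{F5}, take $D_0=K\cap U_i$ if $\dF$ is $p$-adic. Otherwise, $U_i$ is a graded nilpotent Lie group on which $a_i$ acts as a dilation of ratio $\delta<1$. It carries a symmetric subadditive homogeneous norm \cite{HS}, which we make $K_i$-invariant by taking a supremum over $K_i$. Let $D_0$ be the unit ball. The $t$-th term of the sum is $O(\delta^t)$, so it is enough to take $\delta$ small.

Fix $\kappa$ such that $e^{-\kappa|g|/2}$ is integrable. Let $\beta$ and $\eta$ be the probability densities proportional to $e^{-\kappa|g|}$ and $e^{-2\kappa|g|}$. They are bi-$K$-invariant, and
\begin{equation}\label{eq:harnack}
\beta(gwg')\leq e^{\kappa(|g|+|g'|)}\beta(w).
\end{equation}
The smoothed sphere is $\nu_\lambda:=\beta*\delta_{a^\lambda}*\beta$. The \textbf{kernel} of a probability density $\rho$ on $G$ is
$$f_\rho(x,y):=\vol(M)\sum_{w:\ xw=y}\rho(w),\qquad\text{where }\vol(M)=n\vol(M_1).$$
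If $x\sim m$ and $w\sim\rho$ are independent, then $(x,xw)$ has density $f_\rho$ with respect to $m\otimes m$. Kernels integrate to $1$ in each variable, and convolution corresponds to composition of kernels. If $\rho$ is of the form $\beta*\rho'$, then (\ref{eq:harnack}) gives
\begin{equation}\label{eq:harnack2}
f_\rho(xg,y)\leq e^{\kappa|g|}f_\rho(x,y).
\end{equation}

\subsection{Three lemmas}
\begin{lemma}[\textbf{General position}]\label{lem:position}
Let $\varepsilon>0$. There are $R$ and $C$ such that, for all $\lambda,\lambda'$:
\begin{enumerate}[label=(\roman*)]
\item $\nu_{\lambda+\lambda'}\leq C\,\nu_\lambda*\nu_{\lambda'}$,
\item $\nu_\lambda*\nu_{\lambda'}$ is at most $C\nu_{\lambda+\lambda'}$ plus a measure of mass $\varepsilon$,
\item for every probability measure $\tau$, the set $\bigcup_{\lambda''\geq\lambda}B_Ra^{\lambda''}B_R$ has mass at least $1-\varepsilon$ under $\nu_\lambda*\tau$.
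\end{enumerate}
\end{lemma}

\begin{proof}
Almost every $b\in G$ can be written $b=up$ with $u\in N^-$ and $p\in P$. Then
$$a^\lambda ba^{\lambda'}=(a^\lambda ua^{-\lambda})\,a^{\lambda+\lambda'}\,(a^{-\lambda'}pa^{\lambda'}).$$
If $b$ has a fixed absolutely continuous law, the two brackets are tight uniformly in $\lambda,\lambda'$, by \ref{F4}. Taking $b\sim\beta*\beta$ and using (\ref{eq:harnack}) gives (i) and (ii). For (iii), write a sample of $\tau$ as $da^{\lambda'}d'$ with $d,d'\in B_{R_0}$, and note that $\beta*\delta_d\leq C\beta$.
\end{proof}

\begin{lemma}[\textbf{Thickening}]\label{lem:thick}
Let $u$ be uniform in $D_0\subset U_i$, $k$ uniform in $K_i$ and $b\sim\beta$, all independent. The law of $uka^\lambda b$ is at most $C\nu_\lambda$.
\end{lemma}

\begin{proof}
Let $p$ be uniform in a compact neighbourhood of $e$ in $P$. Since $U_iQ_i$ is an open cell of $G$ and $Q_i=K_iP$, the element $ukp$ has a bounded density with compact support. So the law of $ukp\,a^\lambda b$ is at most $C\nu_\lambda$. This element equals $uka^\lambda(a^{-\lambda}pa^\lambda b)$. Given $p$, the bracket has density at least $\beta/C$, by \ref{F4} and (\ref{eq:harnack}).
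\end{proof}

The next lemma is our only use of \ref{A2}. Let $w$ be any random element of $G$. Independently, take the random correspondence, a uniform point $x'\in M'$, and independent $b_1,b_2\sim\beta$. The \textbf{twin endpoints} of $w$ are
$$y_1:=\pi_1(x')\,w\,b_1,\qquad y_2:=\pi_2(x')\,w\,b_2 .$$
We regard the choice of the correspondence as part of $x'$.

\begin{lemma}[\textbf{Twin endpoints}]\label{lem:twin}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\MI(w;y_2\mid x',y_1)+\MI(w;y_1\mid x',y_2)\leq C\log r_n$, whatever the law of $w$.
\item If $\psi\in L^2(m\otimes\beta)$ takes values in a Hilbert space, then
$$\Var(\psi)\leq C\,\dE\Vert\psi(\pi_1x',b_1)-\psi(\pi_2x',b_2)\Vert^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $y':=x'wb_1\in M'$ and $c:=b_1^{-1}b_2$. Then $y_1=\pi_1(y')$ and $y_2=\pi_2(y'c)$, so
$$\MI(w;y_2\mid x',y_1)\leq\MI(w;y'\mid x',y_1)+\MI(w;c\mid x',y').$$
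The first term is at most $\log r_n$, since $y'$ takes at most $r_n$ values given $(x',y_1)$. The second is at most
$$\MI(w,x',b_1;c)=\MI(b_1;c)\leq\dE\log\frac{\beta(b_1c)}{\beta(c)}\leq\kappa\,\dE|b_1| .$$
The same bound holds with the indices exchanged.

(ii) Let $\bar\psi(x):=\int\psi(x,b)\beta(b)\,db$, and let $v$ be the mean over $x$ of the variance of $\psi(x,\cdot)$. The left side is $\Var(\bar\psi)+v$. The expectation on the right is $\dE\Vert\bar\psi(\pi_1x')-\bar\psi(\pi_2x')\Vert^2+2v$. Apply \ref{A2} to each coordinate of $\bar\psi$.
\end{proof}

We will also use the following remark. Let $O$ be a random variable such that $(w,O)$ is independent of $(x',b_1,b_2)$. For $l=1,2$, the law of $O$ given $(x',y_l)$ is its law given $(\pi_lx',y_l)$, so it can be computed in $M$.

\section{Study of the boundary}\label{sec:boundary}
In this section we assume \ref{A1} and \ref{A2}. We denote by $\zeta$ a random point of $G/P$, with $K$-invariant law and independent of everything else. We think of $w\zeta$ as the initial direction of the path $w$, and we call its image in $G/Q_j$ its \textbf{$j$-face}.

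\subsection{Reading a face from the endpoints}
\begin{proposition}\label{prop:decode}
Let $(\lambda_n)$ be subcritical. Along a subsequence, there are $\lambda''_n\geq\lambda_n$, an index $j\in\Delta$ and Borel maps $\Theta_n:M\times M\to G/Q_j$ with the following property. If $x\sim m$ and $w\sim\nu_{\lambda_n''}$ are independent, the distance from $\Theta_n(x,xw)$ to the $j$-face of $w\zeta$ tends to $0$ in probability.
\end{proposition}

\begin{proof}
Let $\cH$ be the set of functions $\varphi:G\to(0,\infty)$ such that $\varphi(e)=1$ and $\varphi(gg')\leq e^{\kappa|g'|}\varphi(g)$ for all $g,g'$. It is compact and metrizable for locally uniform convergence. The group $G$ acts continuously on it by $g\cdot\varphi:=\varphi(g^{-1}\,\cdot)/\varphi(g^{-1})$. The map
$$\Psi:\cH\to L^2(G),\qquad\Psi(\varphi):=\Big(\eta\varphi\Big/\!\int\eta\varphi\Big)^{1/2},$$
is injective, and continuous by dominated convergence. Hence it is a homeomorphism onto its image. Write $\lambda=\lambda_n$, and choose integers $T_n,T_n'$ with
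$$\log r_n\ll T_n\ll T'_n\ll\log n-\ell(a^\lambda).$$

\medskip\noindent\emph{Step 1: a time at which the twin endpoint brings nothing.}
Let $\tau_t:=\eta^{*t}*\nu_\lambda$, and let $A(t)$ be the left side of Lemma \ref{lem:twin}(i) for $w\sim\tau_t$. Write a sample of $\tau_{t+1}$ as $w=g_1w_1$, with $g_1\sim\eta$ and $w_1\sim\tau_t$. Given $g_1$, the point $x'g_1$ is uniform. The chain rule therefore gives
\begin{equation}\label{eq:increment}
A(t+1)-A(t)=\MI(g_1;y_2\mid x',y_1)+\MI(g_1;y_1\mid x',y_2).
\end{equation}
Since $0\leq A\leq C\log r_n$, we can fix $t<T_n$ for which (\ref{eq:increment}) is at most $C\log r_n/T_n=o(1)$.

Put $\rho:=\tau_t*\beta$. It equals $\nu_\lambda*\eta^{*t}*\beta$ by \ref{F1}, so (\ref{eq:harnack2}) applies, and
$$\varphi_{x,y}(g):=f_\rho(xg,y)/f_\rho(x,y)$$
defines an element of $\cH$. It satisfies
\begin{equation}\label{eq:equiv}
\varphi_{xg,y}=g^{-1}\cdot\varphi_{x,y}.
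\end{equation}
If $x\sim m$, $b\sim\beta$ and $y=xg_1w_1b$, the density of $g_1$ given $(x,y)$ is $\Psi(\varphi_{x,y})^2$. For $w\in G$, set $\psi_w(x,b):=\Psi(\varphi_{x,xwb})$.

Recall that $\Vert\sqrt p-\sqrt q\Vert_2^2$ is at most the relative entropy of $p$ with respect to $q$. By our choice of $t$, both $\psi_w(\pi_1x',b_1)$ and $\psi_w(\pi_2x',b_2)$ are within $o(1)$, in mean square, of the square root of the density of $g_1$ given $(x',y_1,y_2)$. Applying Lemma \ref{lem:twin}(ii) for each fixed $w$, we obtain
\begin{equation}\label{eq:var}
\int\Var(\psi_w)\,d\tau_{t+1}(w)\longrightarrow0 .
\end{equation}

\medskip\noindent\emph{Step 2: the endpoints carry information on the first step.}
Let $E:=B_{T'_n}a^\lambda B_{T'_n}$. Markov's inequality gives $\rho(E)\to1$, and \ref{F3} gives $m(yE^{-1})\to0$ uniformly in $y$. The density $f_\rho(\cdot,y)$ gives mass at least $\rho(E)$ to $yE^{-1}$. By Cauchy--Schwarz on this set and on its complement,
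$$\sup_y\int\sqrt{f_\rho(x,y)}\,dm(x)\longrightarrow0 .$$
Let $P_\eta$ be the averaging operator of $\eta$. As $\eta$ is bounded below on balls, \ref{A1} shows that $P_\eta$ has norm at most some $\theta'<1$ on functions of mean zero. Since $f_{\eta*\rho}(x,y)=\int\eta(g)f_\rho(xg,y)\,dg$, we get, for $w\sim\tau_{t+1}$,
\begin{equation}\label{eq:nontrivial}
\dE\big\langle\psi_w(x,b),\sqrt\eta\big\rangle=\int\Big\langle\sqrt{f_{\eta*\rho}(\cdot,y)},\,P_\eta\sqrt{f_\rho(\cdot,y)}\Big\rangle_{L^2(m)}dm(y)\leq\theta'+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: a deterministic limit.}
By (\ref{eq:nontrivial}) and Markov's inequality, the set of $w$ such that $\langle\int\psi_w\,d(m\otimes\beta),\sqrt\eta\rangle\leq(1+\theta')/2$ has $\tau_{t+1}$-mass bounded away from $0$. By (\ref{eq:var}) and Lemma \ref{lem:position}(iii), it contains an element
$$w_n^*=c_na^{\lambda''_n}d_n,\qquad\lambda''_n\geq\lambda_n,$$
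with $c_n,d_n$ bounded and $\Var(\psi_{w_n^*})\to0$. Pass to a subsequence along which $c_n$ converges and $\lambda''=\lambda''_n$ has some type $\Sigma''$. As $\Psi(\cH)$ is compact, we may also assume that $\varphi_{x,xw_n^*b}$ converges in probability to a deterministic element of $\cH$. This element is not the constant $1$, because $\Psi(1)=\sqrt\eta$.

Now $z:=xc_n$ is uniform, and the density of $d_nb$ is within a constant factor of $\beta$. By (\ref{eq:equiv}), there is a deterministic $\varphi_0\neq1$ in $\cH$ such that
\begin{equation}\label{eq:limit}
\varphi_{z,\,za^{\lambda''}b}\longrightarrow\varphi_0\quad\text{in probability, for }(z,b)\sim m\otimes\beta .
\end{equation}

\medskip\noindent\emph{Step 4: the stabilizer of the limit.}
Let $q\in Q_{\Sigma''}$. The element $q_n:=a^{-\lambda''}qa^{\lambda''}$ is bounded by \ref{F4}, and
$$\varphi_{zq,\,zqa^{\lambda''}b}=q^{-1}\cdot\varphi_{z,\,za^{\lambda''}q_nb}.$$
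By (\ref{eq:limit}) and (\ref{eq:harnack}), the left side tends to $\varphi_0$ and the right side to $q^{-1}\cdot\varphi_0$. So the stabilizer of $\varphi_0$ contains $Q_{\Sigma''}$. It is not all of $G$, since $\varphi_0$ would then be a non-trivial homomorphism from $G$ to $(0,\infty)$. It is therefore contained in $Q_j$ for some $j\in\Sigma''$.

It follows that the orbit of $\varphi_0$ is compact, and that $c\cdot\varphi_0\mapsto cQ_j$ is a well-defined continuous map on it. Let $\Theta_n(x,y)$ be the image under this map of a point of the orbit nearest to $\varphi_{x,y}$, chosen measurably. Write $w=ca^{\lambda''}b$ with $c,b\sim\beta$. By (\ref{eq:equiv}) and (\ref{eq:limit}), $\dist(\Theta_n(x,xw),cQ_j)\to0$ in probability. Finally, since $\lambda''_j\to\infty$, the $j$-face of $a^{\lambda''}b\zeta$ tends to $Q_j$. So the distance from $cQ_j$ to the $j$-face of $w\zeta$ also tends to $0$.
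\end{proof}

\subsection{Collisions}
A \textbf{collision at $(\lambda_n)$} is a sequence of random tuples $(x,c,b,c',b')\in M\times G^4$ such that
$$x\,ca^{\lambda_n}b=x\,c'a^{\lambda_n}b',$$
and such that the laws of $(x,c,b)$ and $(x,c',b')$ are at most $C\,m\otimes\beta\otimes\beta$. The index $j$ of Proposition \ref{prop:decode} may be one for which the coordinate of $\lambda_n$ is bounded. The next result replaces it by a useful one.

\begin{proposition}\label{prop:collision}
Let $(\lambda_n)$ be subcritical, of type $\Sigma\neq\emptyset$. There are a subsequence and $i\in\Sigma$ such that the following holds along any further subsequence. If $\lambda'_n\leq\lambda_n$ has type $\Sigma$, then every collision at $(\lambda'_n)$ satisfies $\dist(cQ_i,c'Q_i)\to0$ in probability.
\end{proposition}

\begin{proof}
Take the subsequence, $\lambda''$ and $j$ given by Proposition \ref{prop:decode}. Bold letters denote algebraic groups. Let $\mathbf X$ be the orbit of the base point of $\bG/\mathbf Q_j$ under $\mathbf Q_\Sigma$. It is closed and irreducible, being an image of $\mathbf Q_\Sigma/\mathbf P$. Its tangent space at the base point is spanned by the negative root spaces that involve $\alpha_j$ and no $\alpha_i$ with $i\in\Sigma$. The root system is irreducible, so the lowest root involves all simple roots. Hence $\mathbf X\neq\bG/\mathbf Q_j$. As $G$ is Zariski dense, the stabilizer of $\mathbf X$ in $G$ is a proper subgroup containing $Q_\Sigma$. We choose $i\in\Sigma$ such that it is contained in $Q_i$.

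Consider a collision at $(\lambda'_n)$, and put $g:=ca^{\lambda'}b$ and $g':=c'a^{\lambda'}b'$. Let $w\sim\nu_{\lambda''-\lambda'}$ be independent of it. By Lemma \ref{lem:position}(ii), events of vanishing probability under $m\otimes\nu_{\lambda''}$ also have vanishing probability for $(x,gw)$ and for $(x,g'w)$. Since $xgw=xg'w$, Proposition \ref{prop:decode} shows that the $j$-faces of $gw\zeta$ and $g'w\zeta$ are at distance $o(1)$ in probability. The point $w\zeta$ has the law of $\zeta$ and is independent of the collision. So the same holds for $g\zeta$ and $g'\zeta$.

The tuple $(c,b,c',b')$ is tight. Take any limit in law, denoted by the same letters. On the open cell $N^-P/P$, the maps $a^{\lambda'_n}$ converge locally uniformly to a map $\Pi$ with values in $Q_\Sigma/P$. This map deletes the root coordinates that involve $\Sigma$ and rescales the others, so it sends absolutely continuous laws to absolutely continuous laws on $Q_\Sigma/P$. In the limit, $c\,\Pi(b\zeta)$ and $c'\,\Pi(b'\zeta)$ almost surely have the same $j$-face.

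Condition on $(c,b,c',b')$. We find that $c'^{-1}cq\,\mathbf Q_j\in\mathbf X$ for all $q$ in a subset of $Q_\Sigma$ of positive measure. Such a subset is Zariski dense in $\mathbf Q_\Sigma$. Hence $c'^{-1}c\,\mathbf X\subset\mathbf X$, with equality by dimension. Thus $c'^{-1}c\in Q_i$ almost surely, in every limit.
\end{proof}

\subsection{Conditional measures along $U_i$}\label{sec:leaf}
Fix $i\in\Delta$ and $\lambda$. Let $z\sim m$, $k$ uniform in $K_i$ and $b\sim\beta$ be independent, and put $y:=zka^\lambda b$. The pair $(z,y)$ has the positive density
$$p_\lambda(z,y):=\int_{K_i}f_\beta(zka^\lambda,y)\,dk .$$
For $D\subset U_i$ and $s\leq t$, define
$$\fm_{z,y}(D):=\int_Dp_\lambda(zu,y)\,du,\qquad J_{s,t}:=\log\frac{\fm_{z,y}(D_s)}{\fm_{z,y}(D_t)}\geq0 .$$
The variable $J_{s,t}$ measures how much the paths ending at $y$ branch between the scales $s$ and $t$. We record three symmetries.
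\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For $u\in U_i$, we have $\fm_{zu,y}(D)=\fm_{z,y}(uD)$.
\item\label{S2} For $k\in K_i$, we have $\fm_{zk,y}(D_t)=\fm_{z,y}(D_t)$. So the law of $J_{s,t}$ does not change if we condition on $k$.
\item\label{S3} For $0\leq s\leq\lambda_i$, we have $p_\lambda(z,y)=p_{\lambda-s\mathbf e_i}(za_i^s,y)$. So $J_{s,t}$ has the law of $J_{0,t-s}$ for the parameter $\lambda-s\mathbf e_i$.
\end{enumerate}

\begin{corollary}\label{cor:onescale}
Take $\lambda=\lambda_n$, the subsequence and $i$ as in Proposition \ref{prop:collision}. There is $t_0$ such that, for all large $n$,
$$\dP\big(J_{s,s+7}\leq\tfrac12\big)\geq\tfrac12\qquad\text{for all }0\leq s\leq\lambda_i-t_0 .$$
\end{corollary}

\begin{proof}
Suppose not. By \ref{S3}, along a further subsequence there is $\lambda'\leq\lambda$ of type $\Sigma$ for which $\dP(J_{0,7}>1/2)>1/2$. We work with the parameter $\lambda'$. Given $(z,k,b)$, sample $u$ from the normalized restriction of $\fm_{z,y}$ to $D_0$. Then
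\begin{equation}\label{eq:far}
\dP(u\notin D_7)\geq(1-e^{-1/2})/2 .
\end{equation}
Put $z':=zu$. By \ref{S1}, the density of $(z',y)$ is
$$p_{\lambda'}(z',y)\int_{D_0}\frac{\fm_{z',y}(dv)}{\fm_{z',y}(vD_0)} .$$
Cover $D_0$ by finitely many sets $v_lD_1$. If $v\in v_lD_1$, then $vD_0\supset v_lD_1$, so each of these sets contributes at most $1$ to the integral. The density is therefore at most $Cp_{\lambda'}$.

Sample $(k',b')$ from the conditional law of $(k,b)$ given $(z,y)$, evaluated at $(z',y)$. Then $y=z'k'a^{\lambda'}b'$, and the law of $(z',k',b')$ is at most $C$ times that of $(z,k,b)$. Let $c\sim\beta$ be independent of everything, and put $x:=zc^{-1}=z'(cu)^{-1}$. Given all variables except $c$, the density of $cu$ is at most $C\beta$. Hence $(x,ck,b,cuk',b')$ is a collision at $(\lambda'_n)$.

By Proposition \ref{prop:collision}, $\dist(cQ_i,cuQ_i)\to0$ in probability. The map $u\mapsto uQ_i$ is continuous and injective on the compact set $D_0$, so $u\to e$ in probability. This contradicts (\ref{eq:far}).
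\end{proof}

\section{Proofs of Proposition \ref{prop:lower} and Theorems \ref{thm:main} and \ref{thm:lifting}}\label{sec:proofs}

\subsection{The lower bound: Proof of Proposition \ref{prop:lower}}
Let $E:=\{g:\ \ell(g)\leq\log n-(\log n)^{1/4}\}$. By \ref{F3}, $m(xE)\to0$ uniformly in $x$. By (\ref{eq:clt}), $\dP(w_{t_n(s)}\in E)\to\Phi(s)$. The result follows, since $d_x(t)\geq\dP(w_t\in E)-m(xE)$. \qed

\subsection{The upper bound: Proof of Theorem \ref{thm:main}}

\subsubsection*{a) Almost mixing}
Corollary \ref{cor:onescale} bounds the branching at each scale. We now bound its sum over all scales.

\begin{proposition}\label{prop:sum}
In the setting of Corollary \ref{cor:onescale}, let $T:=\lambda_i-t_0$. Then $\dE J_{3,T}\leq C\log r_n$ for all large $n$.
\end{proposition}

\begin{proof}
For $3\leq t<T$, put
$$\mathcal J_t:=\dE\big[J_{t-1,t+2}\,\mathbf 1_{\{J_{t-1,t+2}\geq\log2\}}\big].$$
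It is enough to show that $\dE J_{t,t+1}\leq7\mathcal J_t$ and that $\sum_t\mathcal J_t\leq C\log r_n$.

\medskip\noindent\emph{Step 1: small branchings are controlled by large ones.}
Call $(z,y)$ \emph{calm} if $J_{t-1,t+2}<\log2$, that is, if $D_{t+2}$ carries more than half of $\fm_{z,y}(D_{t-1})$. Suppose that $(z,y)$ is calm, and let $u\in D_t\setminus D_{t+1}$. The sets $D_{t+2}$ and $uD_{t+2}$ are disjoint and contained in $D_{t-1}$. By \ref{S1}, $\fm_{zu,y}(D_{t+2})<\fm_{z,y}(D_{t+2})$. The pair $(zu,y)$ is then not calm, for otherwise the reverse inequality would hold too. Moreover $uD_t\subset D_{t-1}$, so $\fm_{zu,y}(D_t)\leq2\,\fm_{z,y}(D_t)$.

The measure
$$d\vartheta:=\mathbf 1_{\{u\in D_t\setminus D_{t+1}\}}\,p_\lambda(z,y)\,p_\lambda(zu,y)\,du\,dm(z)\,dm(y)$$
is invariant under $(z,u)\mapsto(zu,u^{-1})$. Hence
$$\dE\big[(1-e^{-J_{t,t+1}})\mathbf 1_{\text{calm}}\big]=\int\frac{\mathbf 1_{\{(z,y)\text{ calm}\}}}{\fm_{z,y}(D_t)}\,d\vartheta\leq2\int\frac{\mathbf 1_{\{(zu,y)\text{ not calm}\}}}{\fm_{zu,y}(D_t)}\,d\vartheta\leq2\,\dP(\text{not calm}).$$
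On the calm event, $J_{t,t+1}\leq2(1-e^{-J_{t,t+1}})$. Therefore $\dE J_{t,t+1}\leq4\,\dP(\text{not calm})+\mathcal J_t\leq7\mathcal J_t$.

\medskip\noindent\emph{Step 2: revealing the path scale by scale.}
Let $\epsilon_0,\epsilon_1,\dots$ be independent, with $\epsilon_s$ uniform in $D_s$. Put
$$u:=\epsilon_0^{-1},\qquad w:=uka^\lambda,\qquad O_s:=u\epsilon_s,\qquad V_t:=\bigcap_{0\leq s\leq t}\epsilon_sD_s .$$
Thus $O_s$ is a noisy observation of $u$ at scale $s$. Take $x\sim m$ and $b\sim\beta$, independent of these variables, and set $z:=xu$ and $y:=xwb$. The triple $(z,k,b)$ is as in Section \ref{sec:leaf}, and it is independent of $\epsilon:=(\epsilon_s)_{s\geq0}$.

The joint density of $(u,O_1,\dots,O_t)$ is a constant times the indicator of $u\in\bigcap_{0\leq s\leq t}O_sD_s$. Integrating over $u$, the density of $(y,O_1,\dots,O_t)$ given $x$, evaluated at the sample, is a constant times $\fm_{z,y}(V_t)$. So the density of the block $\mathbf O_t:=(O_{t-1},\dots,O_{t+3})$ given $(x,y,O_1,\dots,O_{t-2})$, evaluated at the sample, is a deterministic constant times $e^{-Y_t}$, where
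$$Y_t:=\log\frac{\fm_{z,y}(V_{t-2})}{\fm_{z,y}(V_{t+3})}\geq0 .$$

Now take the twin endpoints of $w$. For $l=1,2$, let $Y_t^{(l)}$ be the value of $Y_t$ at $(x,b)=(\pi_lx',b_l)$. Let $\Lambda_l$ be the logarithm, at the sample, of the ratio between the density of $\mathbf O_t$ given $(x',y_1,y_2,O_{\leq t-2})$ and its density given $(x',y_l,O_{\leq t-2})$. Then
$$Y_t^{(1)}-Y_t^{(2)}=\Lambda_1-\Lambda_2,\qquad\dE e^{-\Lambda_l}\leq1,\qquad\dE\Lambda_l=\MI(\mathbf O_t;y_{3-l}\mid x',y_l,O_{\leq t-2}).$$
Let $\chi(\xi):=\min(\xi^2,|\xi|)$. Since $\chi(\xi)\leq3(e^{-\xi}-1+\xi)$ on $\dR$, we have $\dE\chi(\Lambda_l)\leq3\,\dE\Lambda_l$. Also,
$$\Big(\sqrt{1+Y_t^{(1)}}-\sqrt{1+Y_t^{(2)}}\Big)^2\leq\chi(\Lambda_1-\Lambda_2)\leq4\chi(\Lambda_1)+4\chi(\Lambda_2).$$
Each $O_s$ belongs to at most five blocks, and the observations are independent of $(x',y_1,y_2)$ given $w$. By the chain rule, the sum over $t$ of $\dE\Lambda_l$ is at most $5\,\MI(w;y_{3-l}\mid x',y_l)$.

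For almost every $(\epsilon,k)$, the variable $Y_t$ is a bounded function of $(x,b)$, by (\ref{eq:harnack2}). We apply Lemma \ref{lem:twin}(ii) to $\sqrt{1+Y_t}$ for fixed $(\epsilon,k)$, and then Lemma \ref{lem:twin}(i). This gives
\begin{equation}\label{eq:sumvar}
\sum_{3\leq t<T}\dE\Var\big(\sqrt{1+Y_t}\ \big|\ \epsilon,k\big)\leq C\log r_n .
\end{equation}

\medskip\noindent\emph{Step 3: large branchings create variance.}
By \ref{F5}, for $s\geq1$ we always have $V_s\subset D_{s-1}$, and $V_s\supset D_{s+1}$ with probability at least $3/4$. Using this for $s=t-2$ and $s=t+3$, we see that for $\epsilon$ in an event of probability at least $1/2$,
$$J_{t-1,t+2}\leq Y_t\leq J_{t-3,t+4}.$$
Fix such an $\epsilon$, and fix $k$. By \ref{S2} and Corollary \ref{cor:onescale}, $Y_t\leq1/2$ with conditional probability at least $1/2$. Comparing with an independent copy shows that any real random variable satisfies $\Var X\geq\dP(X\leq\xi)\,\dE[((X-\xi)^+)^2]$ for all $\xi$. Therefore
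$$\Var\big(\sqrt{1+Y_t}\ \big|\ \epsilon,k\big)\geq\frac12\,\dE\Big[\Big(\big(\sqrt{1+J_{t-1,t+2}}-\sqrt{3/2}\,\big)^+\Big)^2\Big]\geq\frac{\mathcal J_t}{C},$$
where the last inequality uses $\log2>1/2$. With (\ref{eq:sumvar}), this yields $\sum_t\mathcal J_t\leq C\log r_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
It suffices to show that every subsequence has a further subsequence along which the bound holds. So we may assume that $(\lambda_n)$ has some type $\Sigma$, and we argue by induction on $|\Sigma|$.

If $\Sigma=\emptyset$, then $\lambda$ is constant. The variable $f_{\nu_\lambda}(x,xw)/n$ is at most the kernel of $\nu_\lambda$ on the base $M_1$, evaluated at the projections of $x$ and $xw$. The latter is almost surely finite, and its law does not depend on $n$.

Otherwise, pass to a subsequence, take $i$ and $T$ as in Proposition \ref{prop:sum}, and let $(z,y)$ be as in Section \ref{sec:leaf}. If $c\sim\beta$ is independent, then $(zc^{-1},y)$ has density $f_{\nu_\lambda}$. By (\ref{eq:harnack2}), the theorem for $\lambda$ is thus equivalent to the same bound on $\log f_{\nu_\lambda}(z,y)$.

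Let $u$ be uniform in $D_4$ and $z_1:=zu^{-1}$. The pair $(z_1,y)$ has density $\fm_{z_1,y}(D_4)/|D_4|$. The ratio of $f_{\nu_\lambda}(z_1,y)$ to this density has mean $1$, so it is tight. Moreover $\fm_{z_1,y}(D_4)\leq\fm_{z,y}(D_3)$. Using (\ref{eq:harnack2}) and then Proposition \ref{prop:sum},
$$\log f_{\nu_\lambda}(z,y)\leq\log\fm_{z,y}(D_3)+O_{\dP}(1)\leq\log\fm_{z,y}(D_T)+O_{\dP}(\log r_n).$$
Put $\lambda':=\lambda-T\mathbf e_i$ and $z':=za_i^T$. By \ref{S3} and Lemma \ref{lem:thick},
$$\fm_{z,y}(D_T)=e^{-T\ell(a_i)}\int_{D_0}p_{\lambda'}(z'u,y)\,du\leq Ce^{-T\ell(a_i)}f_{\nu_{\lambda'}}(z',y).$$
The pair $(z',y)$ has density $p_{\lambda'}$, and $\lambda'$ is subcritical of type $\Sigma\setminus\{i\}$. By induction,
$$\log f_{\nu_{\lambda'}}(z',y)\leq\log n-\ell(a^{\lambda'})+O_{\dP}(\log r_n).$$
We conclude since $\ell(a^{\lambda'})+T\ell(a_i)=\ell(a^\lambda)$.
\end{proof}

\begin{corollary}[\textbf{Almost mixing}]\label{cor:almost}
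If $\omega_n\gg\log r_n$, then
$$\sup_{g:\ \ell(g)\geq\log n}\ \int\big(f_{\beta*\delta_g*\beta}-e^{\omega_n}\big)^+\,d(m\otimes m)\longrightarrow0 .$$
\end{corollary}

\begin{proof}
We may assume $\omega_n\ll\log n$. Take any $g_n$ with $\ell(g_n)\geq\log n$, and $\lambda$ such that $g_n\in B_{R_0}a^\lambda B_{R_0}$. By \ref{F3}, there is $\lambda'\leq\lambda$ with $\ell(a^{\lambda'})=\log n-\omega_n/3+O(1)$. By Theorem \ref{thm:spheres}, $f_{\nu_{\lambda'}}$ is at most $e^{2\omega_n/3}$ plus a nonnegative function of integral $o(1)$. This property is preserved under composition with another kernel. Finally, (\ref{eq:harnack}) and Lemma \ref{lem:position}(i) give $\beta*\delta_{g_n}*\beta\leq C\,\nu_{\lambda'}*\nu_{\lambda-\lambda'}$.
\end{proof}

\subsubsection*{b) The last jump}
\begin{proposition}\label{prop:jump}
Let $\mu$ be admissible or equal to $\beta$, and let $t'_n\gg\log r_n$ be integers. Then
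$$\sup_{g:\ \ell(g)\geq\log n}\ \int\big|f_{\mu*\delta_g*\mu^{*t'_n}}-1\big|\,d(m\otimes m)\longrightarrow0 .$$
\end{proposition}

\begin{proof}
Some power of $\mu$ dominates a positive multiple of the uniform measure on the ball of \ref{A1}. So $t$ steps of the walk contract functions of mean zero by a factor $Ce^{-t/C}$ in $L^2(M)$. Choose $\omega_n$ with $\log r_n\ll\omega_n\ll t'_n$. Since $\mu\leq C\beta$, Corollary \ref{cor:almost} gives
$$f_{\mu*\delta_g*\mu}=f'+f'',\qquad0\leq f'\leq Ce^{\omega_n},\qquad f''\geq0,\qquad\int f''\to0,$$
uniformly in $g$. Apply $t'_n-1$ further steps in the second variable. The image of $f''$ still has integral $o(1)$. The image of $f'$ is within $Ce^{\omega_n-t'_n/C}=o(1)$, in $L^2$, of the function $x\mapsto\int f'(x,y)\,dm(y)$. This function equals $1-\int f''(x,y)\,dm(y)$, so it tends to $1$ in $L^1$.
\end{proof}

By \ref{A2}, we can choose $\log r_n\ll t_n'\ll\sqrt{\log n}$. Write
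$$\mu^{*t_n(s)}=\int\mu*\delta_g*\mu^{*t'_n}\ d\mu^{*(t_n(s)-t'_n-1)}(g).$$
By (\ref{eq:clt}), the event $\{\ell(g)<\log n\}$ has probability $\Phi(s)+o(1)$ in this mixture. Proposition \ref{prop:jump} then gives $\int d_x(t_n(s))\,dm(x)\leq\Phi(s)+o(1)$. Together with Proposition \ref{prop:lower}, this shows that
\begin{equation}\label{eq:average}
\int\big|d_x(t_n(s))-\Phi(s)\big|\,dm(x)\longrightarrow0 .
\end{equation}

\subsubsection*{c) Extending the starting point}
For $t\geq1$ we have
\begin{equation}\label{eq:equicont}
|d_{xg}(t)-d_x(t)|\leq\Vert\delta_g*\mu-\mu\Vert_{TV}.
\end{equation}
Given $\varepsilon>0$, choose a compact neighbourhood $\mathcal O$ of $e$ on which the right side is at most $\varepsilon$. Let $x$ be uniform in the fibre of $\bar x$, and $g$ uniform in $\mathcal O$. The density of $xg$ is the pull-back of the density of $\bar xg$ on $M_1$, so it is bounded independently of $n$. By (\ref{eq:average}) and (\ref{eq:equicont}), the average of $|d_x(t_n(s))-\Phi(s)|$ over the fibre is at most $\varepsilon+o(1)$. This is the first claim of Theorem \ref{thm:main}.

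If $\Gamma_n$ is normal, the group $\Gamma/\Gamma_n$ acts transitively on each fibre and commutes with the walk. Hence $d_x(t)$ is constant on fibres, and (\ref{eq:equicont}) makes the convergence uniform above compact sets. \qed

\subsection{Optimal lifting: Proof of Theorem \ref{thm:lifting}}
Choose $\log r_n\ll t'_n\ll R_n$. Let $\rho:=\beta*\delta_{g_n}*\beta^{*t'_n}$ and $E:=B_{R_n-1}g_nB_{R_n-1}$. We have $\rho(E)\to1$ by Markov's inequality. By Proposition \ref{prop:jump}, the set
$$\mathcal B:=\{(x,y)\in M\times M:\ y\notin xE\}$$
has measure $o(1)$.

Take $x,y$ uniform in $\Gamma_n\backslash\Gamma\subset M$ and $c,c'$ uniform in $B_1$, all independent. As in c), the pair $(xc,yc')$ has a bounded density, so it avoids $\mathcal B$ with probability $1-o(1)$. In that case, $y=x\gamma$ for some $\gamma\in cEc'^{-1}\subset B_{R_n}g_nB_{R_n}$. Projecting this equality to $M_1$ shows that $\gamma\in\Gamma$. \qed

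\section{Checking the assumptions}\label{sec:check}
\begin{proposition}
Every sequence of congruence lifts satisfies \ref{A1} and \ref{A2}, with $\log r_n=O(\log\log n)$. For principal congruence lifts, one can take $r_n=O(1)$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:lifts}, with $\Gamma=\Gamma_{W_1}$ and $\Gamma_n=\Gamma_W$. Let $\mathbf M:=\bG(F)\backslash\bG(\mathbb A)$. By strong approximation, $M_n=\mathbf M/W$.

We need property $(\tau)$, whose proof was completed by Clozel \cite{Cl}, in the following uniform form (see \cite[Section 3]{GMO}). There is $\delta>0$ such that, for every place $u$ at which $\bG$ is isotropic, every $g\in\bG(F_u)$, and all unit vectors $\psi_1,\psi_2\in L^2(\mathbf M)$ that have mean zero and are fixed by a good maximal compact subgroup $K_u$,
\begin{equation}\label{eq:tau}
|\langle g\psi_1,\psi_2\rangle|\leq\Xi_u(g)^\delta .
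\end{equation}
Here $\Xi_u$ is the Harish-Chandra function. It tends to $0$ at infinity, so the case $u=v$ gives \ref{A1}.

Now let $u\neq v$ be a finite place, with residue field of size $q_u$. If $q_u$ is large, then $\bG$ is unramified at $u$, and its group of integral points $K_u$ is hyperspecial and is a direct factor of $W_1$. Let $g_u$ be the value of a coroot at a uniformizer. The matrix entries of $g_u^{\pm1}$ have valuation at least $-C$, and Macdonald's formula \cite{Mac} gives $\Xi_u(g_u)\to0$ as $q_u\to\infty$. Call $u$ \emph{good} if all this holds and $\Xi_u(g_u)^\delta\leq1/2$. All but finitely many places are good.

Suppose that $u$ is good and that $W=W^u\times W_u$, where $W_u$ is either $K_u$ or a principal congruence subgroup of $K_u$. For $g\in K_ug_uK_u$, the maps $x\mapsto xW$ and $x\mapsto xgW$ make $\mathbf M/(W\cap gWg^{-1})$ a correspondence on $M_n$. Its degree is at most $q_u^C$, because $W_u\cap g^{\pm1}W_ug^{\mp1}$ contains the principal congruence subgroup lying a bounded number of levels below $W_u$. It depends only on $gW_u$, so there are finitely many such correspondences.

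Take $g$ uniform in $K_ug_uK_u$, and let $\psi\in L^2(M_n)$ have mean zero. We apply (\ref{eq:tau}) to the average of $\psi$ over $K_u$ and obtain
$$\dE\Vert\psi-g\psi\Vert^2=2\Vert\psi\Vert^2-2\,\mathrm{Re}\,\dE\langle g\psi,\psi\rangle\geq\Vert\psi\Vert^2 .$$
So the inequality of \ref{A2} holds with $r_n=q_u^C$.

For principal lifts, one fixed good place serves for all $n$. In general, the level of a congruence subgroup is bounded by a polynomial in its index \cite{Lu}. Hence there is a good place $u$ that does not divide the level and satisfies $q_u\leq C(\log n)^C$. At such a place, $W=W^u\times K_u$.
\end{proof}

\section{Appendix: what remains open?}\label{sec:app}
For lifts that are not normal, the exceptional starting points in Theorem \ref{thm:lifting} do occur. Let $\SL_3(\dZ)$ act on the projective plane modulo a prime $q$. The theorem joins most pairs of points by a matrix of norm $O(q^{1/3})$. However, the matrices of norm at most $T$ send $[1:0:0]$ to only $O(T^3)$ points, so this starting point requires $T$ of order at least $q^{2/3}$.

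We have not proved Peres's conjecture, and Theorem \ref{thm:main} does not cover a finitely supported measure on a lattice in a real group, such as the usual generators of $\SL_2(\dZ)$. The directions of such a walk can be singular with respect to Lebesgue measure, and Hecke correspondences need not preserve them. Finally, Theorem \ref{thm:spheres} concerns typical paths. It does not bound the second moment of $f_{\nu_\lambda}$, and so it does not prove the density hypothesis.

\end{document}
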